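\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[breaklinks]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\En}{\mathcal E}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{From average distortion to bi-Lipschitz distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a metric space $X$ embeds into Hilbert space with quadratic average distortion $K$, or equivalently that $\gamma(A,d_X^2)\le K^2/(1-\lambda_2(A))$ for all symmetric stochastic matrices $A$. We prove that every $n$-point subset of $X$ embeds into Hilbert space with bi-Lipschitz distortion $O(K\sqrt{\log n})$. Naor asked whether $o(\log n)$ is possible. Our bound is optimal for bounded $K$, and it is optimal up to a factor $(\log n)^{\e}$ throughout the range $1\le K\le\sqrt{\log n}$. The corresponding statement for $\ell_1$ fails almost completely: there are $n$-point spaces with bounded average distortion in $\ell_1$ whose bi-Lipschitz distortion in $\ell_1$ is at least of order $(\log n)^{1-\e}$. We also show that finite quadratic average distortion implies Property~A for graphs of bounded degree, and that it does not imply any nontrivial Markov type.
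\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,d)$ be a finite metric space with at least two points, and let $p\in\{1,2\}$. The least distortion of a bi-Lipschitz embedding of $M$ into $\ell_p$ is denoted $c_p(M)$. The \emph{average distortion} $\Av_p(M)$ is the least $K\ge1$ such that for each probability measure $\nu$ on $M$ there is a $1$-Lipschitz map $f:M\to\ell_p$ with
\begin{equation}\label{eq:av}
\iint\|f(x)-f(y)\|_p^p\,d\nu(x)d\nu(y)\ge\frac1{K^p}\iint d(x,y)^p\,d\nu(x)d\nu(y).
\end{equation}
For an infinite space $X$ we let $\Av_p(X)$ be the supremum over its finite subsets. This is the parameter $Av^{(p)}_{\ell_p}(X)$ of~\cite{Nao14}, as one sees by approximating $\nu$ by measures with positive rational weights. The notion goes back to Rabinovich~\cite{Rab08}.

The parameter $\Av_2$ has a spectral description. For a symmetric stochastic matrix $A=(a_{ij})\in M_N(\R)$ with second largest eigenvalue $\lambda_2(A)<1$, let $\gamma(A,d_X^2)$ be the best constant in the inequality
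$$
\frac1{N^2}\sum_{i,j=1}^Nd_X(x_i,x_j)^2\le\frac{\gamma}{N}\sum_{i,j=1}^Na_{ij}d_X(x_i,x_j)^2\qquad(x_1,\ldots,x_N\in X).
$$
Naor's duality theorem~\cite[Cor.~1.4]{Nao14} states that
\begin{equation}\label{eq:duality}
\Av_2(X)^2=\sup_A\,\big(1-\lambda_2(A)\big)\gamma(A,d_X^2).
\end{equation}
Thus $\Av_2(X)<\infty$ exactly when nonlinear spectral gaps with respect to $X$ are comparable to classical ones.

Clearly $\Av_2(M)\le c_2(M)$. In the other direction, a map that satisfies~\eqref{eq:av} may collapse all the short distances, and it is not evident that such maps help at all in building a bi-Lipschitz embedding. Bourgain's theorem~\cite{Bou85} gives $c_2(M)=O(\log|M|)$ with no hypothesis. The following problem was posed at the end of the introduction of~\cite{Nao14}.

\begin{question}[Naor]\label{Q}
Does $\Av_2(X)<\infty$ force $c_2(M)=o(\log|M|)$ for the finite subsets $M$ of $X$?
\end{question}

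Our main result is a positive answer, with the optimal rate.

\begin{theorem}\label{thm:main}
Every metric space $M$ with $n\ge2$ points satisfies
\begin{equation}\label{eq:main}
c_2(M)\le140\,\Av_2(M)\sqrt{\log n}.
\end{equation}
\end{theorem}

Logarithms are natural. Below, $U\lesssim V$ means that $U/V$ is bounded by an absolute constant, subscripts list the parameters on which the constant may depend, and $U\asymp V$ means $U\lesssim V\lesssim U$.

By~\eqref{eq:duality}, Theorem~\ref{thm:main} says that any Euclidean distortion in excess of $\sqrt{\log n}$ is witnessed by a nonlinear spectral gap: for every $n$-point space $(M,d)$ there is a symmetric stochastic matrix $A$ with
$$
\gamma(A,d^2)\gtrsim\frac{c_2(M)^2}{\log n}\cdot\frac1{1-\lambda_2(A)}.
$$

The factor $\sqrt{\log n}$ is necessary. Planar graphs have bounded average distortion~\cite[Sec.~7]{Nao14}, and some of them have Euclidean distortion of order $\sqrt{\log n}$~\cite{NR03}. This leaves open the possibility of a better dependence on $\Av_2(M)$, such as $\sqrt{\Av_2(M)\log n}$, which is the shape of the bound that measured descent~\cite{KLMN05} gives in terms of padded partitions. The next theorem rules this out. Together with Bourgain's theorem, it shows that~\eqref{eq:main} gives the correct power of $\log n$ for every size of the average distortion.

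\begin{theorem}\label{thm:sharp}
Fix $\e\in(0,1)$ and $\alpha\in[0,\frac12]$. For arbitrarily large $n$ there is an $n$-point metric space $M$ with
$$
\Av_2(M)\lesssim_\e(\log n)^\alpha\qquad\text{and}\qquad c_2(M)\gtrsim_\e(\log n)^{\alpha+\frac12-\e}.
$$
\end{theorem}

We do not know whether the loss of $\e$ can be removed when $\alpha>0$. The same construction shows that Theorem~\ref{thm:main} depends on the target being Hilbertian.

\begin{theorem}\label{thm:l1}
Fix $\e\in(0,1)$. For arbitrarily large $n$ there is an $n$-point metric space $M$ with $\Av_1(M)\lesssim_\e1$ and $c_1(M)\gtrsim_\e(\log n)^{1-\e}$.
\end{theorem}

\subsection{Classes of spaces, and earlier work}
Distortion $O(\sqrt{\log n})$ is known for planar graphs~\cite{Rao99} and more generally for spaces with good padded partitions~\cite{KLMN05}. These spaces have bounded average distortion~\cite[Sec.~7]{Nao14}, so they fall under Theorem~\ref{thm:main}. The same bound holds for spaces that embed quasisymmetrically into Hilbert space, by a theorem of Chang, Naor and Ren~\cite{CNR24}; that class contains $\ell_1$, for which $\Av_2=\infty$. All of these arguments start from a hypothesis that controls every pair of points at a given scale. No such control is available in Question~\ref{Q}. For instance, if $p>2$ then $\Av_2(\ell_p)\lesssim p$ by~\cite[Cor.~1.6]{Nao14}, but $\ell_p$ does not even embed coarsely into Hilbert space~\cite{JR06}.

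The space $\ell_p$ was the motivation for Question~\ref{Q}. That case was settled by Naor and Ren~\cite{NR25}, who obtained distortion $p^3(\log n)^{1/2+o(1)}$ by an argument that uses the geometry of $L_p$. Theorem~\ref{thm:main} has the following consequences.

\begin{corollary}\label{cor:examples}
Let $M$ be a metric space with $n\ge2$ points.
\begin{enumerate}
\item If $2\le p<\infty$ and $M$ is a subset of $\ell_p$ or of the Schatten class $S_p$, then $c_2(M)\lesssim p\sqrt{\log n}$.
\item If $M$ is a subset of a Hadamard space whose Izeki--Nayatani invariant is $\delta<1$, then $c_2(M)\lesssim\sqrt{(\log n)/(1-\delta)}$. In particular, $c_2(M)\lesssim\sqrt{\log n}$ for subsets of Hadamard manifolds and of complete $CAT(0)$ cube complexes, regardless of the dimension.
\end{enumerate}
\end{corollary}

We make no claim that the power of $\log n$ in the first assertion is optimal.

\subsection{Partitions and Property A}
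The proof of Theorem~\ref{thm:main} produces Lipschitz partitions of unity. Balls $B(x,r)$ are always closed, and we write $V(r)\eqdef\max_{x\in M}|B(x,r)|$.

\begin{theorem}\label{thm:pou}
Let $(M,d)$ be a finite metric space and $r>0$. There is a finite family $\U$ of functions $u:M\to[0,1]$, each supported in a ball of radius $3r$, such that $\sum_{u\in\U}u^2=1$ and for all $x,y\in M$,
$$
\sum_{u\in\U}\big(u(x)-u(y)\big)^2\lesssim\Av_2(M)^2\,\frac{d(x,y)^2}{r^2}\sum_{j=0}^\infty\frac{\log\big(2V(8^{j+2}r)\big)}{64^j}.
$$
\end{theorem}

\begin{corollary}\label{cor:partitions}\
\begin{enumerate}
\item For every $n$-point metric space $M$ and every $\Delta>0$ there is a random partition of $M$ into sets of diameter at most $\Delta$ that separates each pair $x,y$ with probability $\lesssim\Av_2(M)\sqrt{\log n}\cdot d(x,y)/\Delta$.
\item A connected graph $G$ of bounded degree with $\Av_2(G)<\infty$ has Yu's Property~A, and hence embeds coarsely into Hilbert space.
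\end{enumerate}
\end{corollary}

For subsets of $\ell_p$ with $p>2$, the first assertion replaces the factor $p^2\sqrt{\log n}$ of~\cite{NR25} by $p\sqrt{\log n}$. In connection with the second assertion, we note that Property~A for $CAT(0)$ groups was recently obtained in~\cite{Iso26}, also through partitions of unity.

An appendix of~\cite{Nao14} exhibits a space of Markov type $2$, in the sense of Ball~\cite{Bal92}, whose average distortion is infinite. The opposite implication fails as well.

\begin{theorem}\label{thm:markov}
There is a metric space $X$ with $\Av_2(X)<\infty$ that does not have Markov type $p$ for any $p>1$.
\end{theorem}

\subsection{The method}
We repeatedly split a probability measure on $M$ into pieces. If a piece is spread over distances of order $r$, we tilt it slightly by the coordinates of a map that satisfies~\eqref{eq:av}. This lowers the entropy, at a cost in Dirichlet energy of $O(K^2/r^2)$ per unit of entropy. Only $\log n$ units of entropy are available, and they are shared by all the scales.

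Recursive partitioning by means of nonlinear spectral gaps is due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten~\cite{ANNRW18}, who use sharp cuts. The use of small adaptive tilts in place of cuts is modeled on Eldan's stochastic localization~\cite{Eld13}. Charging the steps to an entropy is familiar from correlation rounding~\cite{BRS11}, and the telescoping over scales plays the role that ball growth plays in~\cite{KLMN05}. We avoid stochastic calculus by choosing the splitting to minimize a suitable functional.

The examples combine the code quotients of Khot and Naor~\cite{KN06}, a recursive gluing related to the edge substitutions of~\cite{NR03,JLM11}, and a sparse version of the $\Z/2$-covers of Arzhantseva, Guentner and \v{S}pakula~\cite{AGS12}.

\section{Reduction to a single Dirichlet form}\label{sec:dual}

In Sections~\ref{sec:dual}--\ref{sec:proof}, $(M,d)$ is a metric space with $n\ge2$ points and $K=\Av_2(M)$. A \emph{weight} is a symmetric function $w:M\times M\to[0,\infty)$ that is positive off the diagonal and satisfies
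$$
\sum_{x,y\in M}w(x,y)d(x,y)^2=1.
$$
The following separation argument is standard; compare~\cite{LLR95}.

\begin{lemma}\label{lem:minimax}
Let $\mathcal F$ be a family of maps from $M$ into Hilbert spaces such that $\sqrt s\,\Phi\oplus\sqrt{1-s}\,\Psi\in\mathcal F$ whenever $\Phi,\Psi\in\mathcal F$ and $s\in(0,1)$. Suppose that for every weight $w$ some $\Phi\in\mathcal F$ satisfies
$$
\sum_{x,y\in M}w(x,y)\|\Phi(x)-\Phi(y)\|^2\le L^2.
$$
Then $\mathcal F$ contains an $L'$-Lipschitz map for every $L'>L$.
\end{lemma}

\begin{proof}
The vectors $(\|\Phi(x)-\Phi(y)\|^2/d(x,y)^2)_{\{x,y\}}$, indexed by unordered pairs of distinct points, form a convex set as $\Phi$ ranges over $\mathcal F$. Suppose that this set misses the open convex set of vectors all of whose entries are less than $(L')^2$. Then there is a probability vector $a$ whose scalar product with every vector of the first set is at least $(L')^2$. After mixing $a$ with a small multiple of the uniform vector, its entries are positive and all these scalar products still exceed $L^2$. The weight $w(x,y)=a_{\{x,y\}}/(2d(x,y)^2)$ contradicts the hypothesis.
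\end{proof}

\section{Splitting and entropy}\label{sec:split}

Fix a weight $w$, and define a probability measure of full support by
$$
\mu(x)\eqdef\sum_{y\in M}w(x,y)d(x,y)^2.
$$
For $u:M\to[0,\infty)$ write $m(u)\eqdef\sum_x\mu(x)u(x)^2$. If $u\ne0$, let $\nu_u$ be the probability measure $\mu u^2/m(u)$. For $r>0$ define
\begin{align*}
H(u)&\eqdef m(u)\sum_{x\in M}\nu_u(x)\log\frac1{\nu_u(x)},\qquad H(0)\eqdef0,\\
\En_r(u)&\eqdef\sum_{\substack{x,y\in M\\d(x,y)\le r}}w(x,y)\big(u(x)-u(y)\big)^2,\\
q_r(u)&\eqdef\min_{o\in M}\sum_{x\notin B(o,r)}\mu(x)u(x)^2.
\end{align*}
These functions of $u$ are nonnegative, continuous and homogeneous of degree $2$.

A \emph{splitting} of $u$ is a finite family $(u_j)$ of nonnegative functions with $\sum_ju_j^2=u^2$. Terms that vanish identically may be added or discarded freely. Every splitting satisfies
\begin{equation}\label{eq:q}
\sum_jq_r(u_j)\le q_r(u)
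\end{equation}
and
\begin{equation}\label{eq:entropy}
H(u)-\sum_jH(u_j)=\sum_jm(u_j)D(\nu_{u_j}\|\nu_u),
\end{equation}
where $D(\nu'\|\nu)=\int\log(\nu'/\nu)\,d\nu'\ge0$ is the relative entropy. By Jensen's inequality, for $S\subseteq M$,
\begin{equation}\label{eq:support}
\nu'(S)=1\implies D(\nu'\|\nu)\ge\log\frac1{\nu(S)}.
\end{equation}

If $v=(v_j)$ is a splitting of the constant function $1$, viewed as a map from $M$ to a Euclidean unit sphere, then $(uv_j)$ is a splitting of $u$. Expanding the squares gives
\begin{equation}\label{eq:ims}
\sum_j\En_r(uv_j)-\En_r(u)=\sum_{\substack{x,y\in M\\d(x,y)\le r}}w(x,y)u(x)u(y)\|v(x)-v(y)\|_2^2.
\end{equation}
To estimate the right hand side, note that $2u(x)u(y)\le u(x)^2+u(y)^2$ and the symmetry of $w$ give, for every $S\subseteq M$,
\begin{equation}\label{eq:amgm}
\sum_{x,y\in S}w(x,y)d(x,y)^2u(x)u(y)\le\sum_{x\in S}\mu(x)u(x)^2.
\end{equation}

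Call $u$ \emph{$r$-small} if it is supported in a ball of radius $3r$. The next lemma is the main step.

\begin{lemma}\label{lem:one scale}
For every $r>0$, every $u:M\to[0,\infty)$ has a splitting $(u_j)$ into $r$-small functions such that
\begin{equation}\label{eq:one scale}
r^2\Big(\sum_j\En_r(u_j)-\En_r(u)\Big)\le5K^2\Big(H(u)-\sum_jH(u_j)\Big)+3q_r(u).
\end{equation}
\end{lemma}

\begin{proof}
For $z:M\to[0,\infty)$ put
$$
F(z)\eqdef r^2\En_r(z)+5K^2H(z)+3q_r(z)\mathbf 1_{\{z\text{ is not $r$-small}\}}.
$$
The $r$-small functions form a closed cone, so $F$ is lower semicontinuous and homogeneous of degree $2$.

We claim that $\sum_jF(u_j)$ attains its minimum over all splittings of $u$. Given a splitting, apply Carath\'eodory's theorem for cones to the vectors $(u_j^2,F(u_j))\in\R^{n+1}$. By homogeneity, this yields a splitting with $n+1$ terms and the same value of $\sum_jF(u_j)$. The splittings with $n+1$ terms form a compact set, and the claim follows.

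Let $(u_j)$ be a minimizer. Then $\sum_jF(u_j)\le F(u)$, which implies~\eqref{eq:one scale}. It remains to prove that every $u_j$ is $r$-small. By minimality, it suffices to show that any $z$ which is not $r$-small has a splitting $(z_i)$ with $\sum_iF(z_i)<F(z)$. We may assume that $m(z)=1$. Write $\nu=\nu_z$ and $q=q_r(z)$. Since $\mu$ has full support, $q>0$.

\medskip
\noindent{\bf Case 1.} $q\ge\frac12$. Every ball of radius $r$ has $\nu$-measure at most $\frac12$, so $\iint d^2\,d\nu d\nu\ge r^2/2$. By~\eqref{eq:av} there is a $1$-Lipschitz map $f=(f_1,\ldots,f_n):M\to\ell_2^n$ with
\begin{equation}\label{eq:variance}
\int f\,d\nu=0\qquad\text{and}\qquad\int\|f\|_2^2\,d\nu\ge\frac{r^2}{4K^2}.
\end{equation}
Choose $\eta>0$ so that $\eta|f_i|\le\frac12$ for all $i$, and consider the $2n$ functions
$$
v_{i,\pm}\eqdef\sqrt{\frac{1\pm\eta f_i}{2n}}.
$$
They form a splitting of $1$. Since $(\sqrt a-\sqrt b)^2\le(a-b)^2/2$ for $a,b\ge\frac12$, we have $\|v(x)-v(y)\|_2^2\le\eta^2d(x,y)^2/(2n)$. Hence, by~\eqref{eq:ims} and~\eqref{eq:amgm}, replacing $z$ by $(zv_{i,\pm})$ raises the first term of $F$ by at most $\eta^2r^2/(2n)$.

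Each $zv_{i,\pm}$ has mass $1/(2n)$, and its associated probability measure is $(1\pm\eta f_i)\nu$. For $|a|<1$ we have
$$
(1+a)\log(1+a)+(1-a)\log(1-a)\ge a^2.
$$
Therefore, by~\eqref{eq:entropy} and~\eqref{eq:variance}, the second term of $F$ drops by at least
$$
5K^2\cdot\frac{\eta^2}{2n}\int\|f\|_2^2\,d\nu\ge\frac54\cdot\frac{\eta^2r^2}{2n}.
$$
By~\eqref{eq:q} the third term does not increase. So the total strictly decreases.

\medskip
\noindent{\bf Case 2.} $q<\frac12$. Choose $o\in M$ so that $S\eqdef M\smallsetminus B(o,r)$ satisfies $\nu(S)=q$. Define
$$
\theta(x)\eqdef\frac\pi2\min\Big\{1,\frac{(d(x,o)-2r)_+}{r}\Big\},\qquad z_0\eqdef z\cos\theta,\qquad z_1\eqdef z\sin\theta.
$$
Then $z_0$ is $r$-small and $z_1$ is supported in $S$. If $d(x,y)\le r$ and $\theta(x)\ne\theta(y)$, then one of $x,y$ lies outside $B(o,2r)$, and so both lie in $S$. By~\eqref{eq:ims} and~\eqref{eq:amgm}, the first term of $F$ rises by at most $\pi^2q/4$. By~\eqref{eq:entropy} and~\eqref{eq:support}, the second term drops by at least $5K^2m(z_1)\log2\ge3m(z_1)$. The third term changes from $3q$ to at most $3m(z_1)$. Altogether,
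\[
F(z_0)+F(z_1)-F(z)\le\Big(\frac{\pi^2}4-3\Big)q<0.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Keep the weight $w$ fixed. Choose $r_0\ge\diam(M)$ and put $r_k=8^{-k}r_0$. Let $\U_0$ consist of the constant function $1$. For $k\ge1$, obtain $\U_k$ by applying Lemma~\ref{lem:one scale} with $r=r_k$ to each member of $\U_{k-1}$. Thus $\U_k$ is a splitting of $1$ into $r_k$-small functions. Write
$$
e_k\eqdef\sum_{u\in\U_k}\En_{r_k}(u),\qquad h_k\eqdef\sum_{u\in\U_k}H(u),\qquad Q_k\eqdef\sum_{u\in\U_{k-1}}q_{r_k}(u).
$$
Then $e_0=0$ and $\log n\ge h_0\ge h_1\ge\cdots\ge0$. Since $\En_{r_k}\le\En_{r_{k-1}}$, summing~\eqref{eq:one scale} gives
\begin{equation}\label{eq:recursion}
r_k^2(e_k-e_{k-1})\le5K^2(h_{k-1}-h_k)+3Q_k.
\end{equation}

The trivial bound $Q_k\le1$ would introduce the number of scales. Instead we charge $Q_k$ to the entropy as well.

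\begin{lemma}\label{lem:Q}
For every $k\ge1$ we have $Q_k\le h_{k-1}-h_{k+1}$.
\end{lemma}

\begin{proof}
Let $u\in\U_{k-1}$, and let $z\in\U_{k+1}$ be one of its descendants. The support of $z$ has diameter at most $6r_{k+1}\le r_k$. So it lies in a ball of radius $r_k$, and its $\nu_u$-measure is at most $1-q_{r_k}(u)/m(u)$. By~\eqref{eq:support}, $D(\nu_z\|\nu_u)\ge q_{r_k}(u)/m(u)$. The descendants $z$ form a splitting of $u$, so~\eqref{eq:entropy} gives $H(u)-\sum_zH(z)\ge q_{r_k}(u)$. Now sum over $u$.
\end{proof}

Define $\Phi_k(x)\eqdef(u(x))_{u\in\U_k}$. This is a unit vector with nonnegative entries. Hence $\|\Phi_k(x)-\Phi_k(y)\|_2^2\le2$, with equality when $d(x,y)>6r_k$. In particular,
\begin{equation}\label{eq:level energy}
\sum_{x,y\in M}w(x,y)\|\Phi_k(x)-\Phi_k(y)\|_2^2\le e_k+2\sum_{\substack{x,y\in M\\d(x,y)>r_k}}w(x,y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
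Sum~\eqref{eq:recursion} over $1\le k\le N$, use Lemma~\ref{lem:Q} and $r_k^2=r_{k-1}^2/64$, and let $N\to\infty$. This gives
$$
\frac{63}{64}\sum_{k=1}^\infty r_k^2e_k\le(5K^2+6)\log n.
$$
Let $\Phi\eqdef\bigoplus_{k\ge1}r_k\Phi_k$. Since $\sum_{k:\,r_k<s}r_k^2\le\frac{64}{63}s^2$ for all $s>0$, it follows from~\eqref{eq:level energy} that
$$
\sum_{x,y\in M}w(x,y)\|\Phi(x)-\Phi(y)\|_2^2\le\frac{64}{63}\big((5K^2+6)\log n+2\big)\le15K^2\log n.
$$
Given distinct $x,y\in M$, let $k\ge1$ be minimal with $6r_k<d(x,y)$. Then $r_k\ge d(x,y)/48$, and therefore
$$
\|\Phi(x)-\Phi(y)\|_2\ge\sqrt2\,r_k\ge\frac{d(x,y)}{34}.
$$
So $34\Phi$ is noncontracting. The noncontracting maps therefore satisfy the hypotheses of Lemma~\ref{lem:minimax} with $L=34\sqrt{15}\,K\sqrt{\log n}<140K\sqrt{\log n}$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:pou}]
Run the construction with $r_0=8^kr$, where $k\ge1$ is so large that $r_0\ge\diam(M)$. Then $r_k=r$. We have $Q_i\le1$ and $h_{i-1}\le\log V(3r_{i-1})$. So, by~\eqref{eq:recursion}, the right hand side of~\eqref{eq:level energy} is at most
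$$
\frac2{r^2}+\sum_{j=0}^\infty\frac{5K^2\log V(24\cdot8^jr)+3}{64^jr^2}.
$$
This bound does not depend on $w$. Apply Lemma~\ref{lem:minimax} to the maps $x\mapsto(u(x))_{u\in\U}$, where $\U$ ranges over the splittings of $1$ into $r$-small functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partitions}]
For the first assertion take $\U$ from Theorem~\ref{thm:pou} with $r=\Delta/6$, and use the rounding of Kleinberg and Tardos~\cite{KT02}. Namely, sample $(u_1,s_1),(u_2,s_2),\ldots$ independently and uniformly from $\U\times[0,1]$, and label $x$ by the first $i$ for which $s_i<u_i(x)^2$. Points with a common label lie in a ball of radius $3r$. The probability that $x$ and $y$ get different labels is
$$
\frac{\sum_u|u(x)^2-u(y)^2|}{\sum_u\max\{u(x)^2,u(y)^2\}}\le2\Big(\sum_u\big(u(x)-u(y)\big)^2\Big)^{\frac12},
$$
and it remains to use $V\le n$.

For the second assertion, note that $\log V(s)\lesssim_Gs$ for every finite $M\subseteq G$. Fix $r\ge1$. The kernel $\kappa(x,y)=\sum_uu(x)u(y)$ on $M\times M$ is positive semidefinite, vanishes when $d(x,y)>6r$, and satisfies $0\le1-\kappa(x,y)\lesssim_Gd(x,y)^2/r$. A pointwise limit along an exhaustion of $G$ has the same properties on $G\times G$. The existence of such kernels for all $r$ implies Property~A~\cite{Tu01}, which in turn implies coarse embeddability~\cite{Yu00}.
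\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
By~\cite[Sec.~4]{Nao14}, if $X=[H,Z]_\theta$ is a complex interpolation space with $H$ Hilbertian, and $X$ has $2$-smoothness constant $S$, then $\gamma(A,\|\cdot\|_X^2)\lesssim S^2/(\theta(1-\lambda_2(A)))$. For $\ell_p$ and $S_p$ one can take $\theta=2/p$ and $S=\sqrt{p-1}$~\cite{BCL94}. So $\Av_2\lesssim p$ for both spaces, by~\eqref{eq:duality}.

For the second assertion, let $\nu$ be a probability measure with full support on $M$, and let $b$ be its barycenter. By the definition of the invariant~\cite{IN05}, there is a $1$-Lipschitz map $f:M\to\ell_2$ with $\|f(x)\|_2=d(x,b)$ and $\|\int f\,d\nu\|_2^2\le\delta\int\|f\|_2^2\,d\nu$. Then
$$
\iint\|f(x)-f(y)\|_2^2\,d\nu d\nu\ge2(1-\delta)\int d(x,b)^2d\nu\ge\frac{1-\delta}2\iint d(x,y)^2\,d\nu d\nu.
$$
Hence $\Av_2(M)^2\le2/(1-\delta)$. Finally, $\delta=0$ for Hadamard manifolds~\cite{IN05}, and $\delta\le\frac12$ for complete $CAT(0)$ cube complexes~\cite{FT12}.
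\end{proof}

\section{Spaces modeled on graphs of large girth}\label{sec:girth}

We now prepare the examples. The goal of this section is Proposition~\ref{prop:av}, which bounds the average distortion of spaces that are assembled from small pieces along a suitable graph. Throughout, $p\in\{1,2\}$. Graphs may be disconnected and may have multiple edges, but they have no loops.

The following reduction to one scale is of the kind used in~\cite{Rab08} and~\cite[Sec.~7]{Nao14}.

\begin{lemma}\label{lem:criterion}
Let $(M,d)$ be a finite metric space and $K\ge1$. Suppose that whenever $r>0$ and a probability measure $\nu$ gives mass at most $\frac12$ to all balls of radius $r$, some $1$-Lipschitz $f:M\to\ell_p$ satisfies $\iint\|f(x)-f(y)\|_p^p\,d\nu d\nu\ge(r/K)^p$. Then $\Av_p(M)\lesssim K$.
\end{lemma}

\begin{proof}
Given $\nu$, let $s\ge0$ be minimal such that $\nu(B(o,s))>\frac12$ for some $o\in M$, and put $h=(d(o,\cdot)-s)_+$. Then
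$$
\Big(\iint d^p\,d\nu d\nu\Big)^{\frac1p}\le2s+2\|h\|_{L_p(\nu)},\qquad\iint|h(x)-h(y)|^p\,d\nu d\nu\ge\|h\|^p_{L_p(\nu)}.
$$
If $\|h\|_{L_p(\nu)}\ge s$, use the map $h$. Otherwise apply the hypothesis with $r=s/2$.
\end{proof}

\begin{lemma}\label{lem:cover}
For every $\Delta\in\N$ there is $C=C(\Delta)$ with the following property. Let $G_0$ be a finite graph with degrees at most $\Delta$, and let $R\ge\max\{10,\log|G_0|\}$ be an integer. Then there are a covering $G\to G_0$, an integer $N\le CR$ and a map $\chi:G\to\{0,1\}^N$ such that:
\begin{enumerate}
\item the number of sheets of the covering is between $2^R$ and $e^{CR}$;
\item $G$ has girth greater than $10R$;
\item $\|\chi(a)-\chi(b)\|_1=1$ if $d_G(a,b)=1$, and $\|\chi(a)-\chi(b)\|_1\ge R/2$ if $d_G(a,b)=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first obtain large girth by Margulis's method~\cite{Mar82}. Orient the edges of $G_0$ and label them by $\{1,\ldots,2\Delta\}$ so that edges with a common endpoint have different labels. Fix $a_1,\ldots,a_{2\Delta}\in SL_2(\Z)$ that freely generate a free group. There is an integer $Q$ with $\log Q\lesssim_\Delta R$ such that no nontrivial reduced word of length at most $10R$ in these matrices equals the identity modulo $Q$. Let $G_1$ have vertex set $G_0\times SL_2(\Z/Q\Z)$, and lift an edge from $v$ to $v'$ with label $i$ to the edges from $(v,h)$ to $(v',ha_i)$. Then $G_1$ covers $G_0$ and has girth greater than $10R$, and $\log|G_1|\lesssim_\Delta R$.

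Next, color the edges of $G_1$ independently and uniformly by $\{1,\ldots,N\}$, where $N\ge R$. Consider a path with $R$ distinct edges. The probability that at least $R/4$ of its edges repeat an earlier color is at most $2^R(R/N)^{R/4}$. If this does not happen, then at least $R/2$ colors occur exactly once on the path. There are at most $|G_1|\Delta^R$ such paths. So, if $N$ is a large enough multiple of $R$, depending only on $\Delta$, some coloring is good for all of them.

Let $G$ have vertex set $G_1\times\F_2^N$, and lift an edge $\{a,b\}$ of color $i$ to the edges $\{(a,y),(b,y+e_i)\}$. Take $\chi$ to be the second coordinate. A geodesic of length $R$ in $G$ projects to a nonbacktracking walk in $G_1$, whose edges are distinct because of the girth. This gives (3), and (1) and (2) are clear.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $G,R,C$ be as in Lemma~\ref{lem:cover}. Let $\sigma$ be a probability measure on $G$ that gives mass less than $\frac14$ to every ball of radius $R$. Then there is a $1$-Lipschitz map $F:G\to\ell_p$ whose image has diameter at most $(CR)^{1/p}$, and which satisfies
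$$
\iint\|F(a)-F(b)\|_p^p\,d\sigma(a)d\sigma(b)\ge\frac R{40}.
$$
\end{lemma}

\begin{proof}
If every Hamming ball of radius $R/10$ has $\chi_*\sigma$-measure less than $\frac12$, take $F=\chi$. Otherwise there is $o\in\{0,1\}^N$ such that the set $Y=\{a:\|\chi(a)-o\|_1\le R/10\}$ has measure at least $\frac12$. Let $Y'=\{a:\|\chi(a)-o\|_1\le R/5\}$. By (3), no two points of $Y'$ are at distance exactly $R$. So each connected component of the subgraph induced on $Y'$ lies in a ball of radius $R$, and has measure less than $\frac14$.

Assign distinct standard basis vectors to these components. For $a\in Y'$, let $F(a)$ be the vector of its component multiplied by
$$
\min\big\{R/5-\|\chi(a)-o\|_1,\ (R/10)^{1/p}\big\},
$$
and let $F=0$ off $Y'$. Then $F$ is $1$-Lipschitz along edges, and $\|F\|_p^p\le R/10$ with equality on $Y$. The pairs of points of $Y$ that lie in different components have measure at least $\frac12\cdot\frac14$, and each such pair contributes $R/5$.
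\end{proof}

\begin{proposition}\label{prop:av}
Let $G,R,\Delta$ be as in Lemma~\ref{lem:cover}, and let $g,t,\ell\in\N$ satisfy $gt\le R$. Let $M$ be a finite set. Suppose that to each $\xi\in M$ are assigned a connected subgraph $T_\xi$ of $G$ and a vertex $\beta(\xi)\in T_\xi$ with $T_\xi\subseteq B(\beta(\xi),g)$, and that each vertex of $G$ lies in $T_\xi$ for at most $\ell$ points $\xi$. Let $\rho:M\times M\to[0,\infty]$ be the shortest path distance of a graph on $M$ whose edges have length at least $1$, and in which $T_\xi\cap T_\zeta\ne\emptyset$ for all adjacent $\xi,\zeta$. Then
$$
\Av_p\big(M,\min\{\rho,t\}\big)\lesssim_{\Delta,\ell}1+\frac{gt}{R^{1/p}}.
$$
\end{proposition}

\begin{proof}
Write $d=\min\{\rho,t\}$. A map is $1$-Lipschitz for $d$ if it is $1$-Lipschitz for $\rho$ and its image has diameter at most $t$. Also, $\beta:(M,\rho)\to G$ is $2g$-Lipschitz. We verify the hypothesis of Lemma~\ref{lem:criterion}. Let $\nu$ give mass at most $\frac12$ to all $d$-balls of radius $r$, so that $r<t$. Put $\sigma=\beta_*\nu$.

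\medskip
\noindent{\bf Case 1.} Some ball $B(\xi_0,r/2)$ has $\nu$-measure at least $1/(16\ell)$. The complement of $B(\xi_0,r)$ has measure at least $\frac12$. So the function $f=d(\xi_0,\cdot)$ satisfies $\iint|f(\xi)-f(\zeta)|^p\,d\nu d\nu\gtrsim r^p/\ell$.

\medskip
\noindent{\bf Case 2.} Every ball of radius $R$ in $G$ has $\sigma$-measure less than $\frac14$. Take $F$ from Lemma~\ref{lem:spread} and put $f=\min\{1/(2g),t/(CR)^{1/p}\}\,F\circ\beta$. This map is $1$-Lipschitz for $d$, and
$$
\Big(\iint\|f(\xi)-f(\zeta)\|_p^p\,d\nu d\nu\Big)^{\frac1p}\gtrsim_\Delta\min\Big\{\frac{R^{1/p}}g,t\Big\}\ge\frac r{1+gt/R^{1/p}}.
$$

\medskip
\noindent{\bf Case 3.} Neither of the above holds. Let $W\subseteq G$ be a ball of radius $R$ with $\sigma(W)\ge\frac14$. Since $W$ is a tree, it has a vertex $b$ such that each component of $W\smallsetminus\{b\}$ has measure at most $\sigma(W)/2$. The ball $W'=B(b,4R)$ is also a tree, and it contains $W$. Put $M_b=\{\xi:b\in T_\xi\}$, so $|M_b|\le\ell$, and define
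$$
h(\xi)\eqdef\min\Big\{\rho(\xi,M_b),\ \frac r2,\ \frac{(3R-d_G(b,\beta(\xi)))_+}{2g}\Big\}.
$$
If $h(\xi)>0$ then $T_\xi$ lies in a single component of $W'\smallsetminus\{b\}$. Assign distinct standard basis vectors to these components, and let $f(\xi)$ be $h(\xi)$ times the vector of the component that contains $T_\xi$. Put $f(\xi)=0$ if $h(\xi)=0$. Adjacent points at which $h$ is positive use the same vector, because their subgraphs meet. Hence $f$ is $1$-Lipschitz for $\rho$. Its image has diameter at most $r$, so it is $1$-Lipschitz for $d$.

Since Case 1 fails, the set $Z=\{\xi:\rho(\xi,M_b)<r/2\}$ has measure at most $\frac1{16}\le\sigma(W)/4$. So $Y=\beta^{-1}(W)\smallsetminus Z$ has measure at least $3\sigma(W)/4$. On $Y$ we have $h=r/2$, because $W\subseteq B(b,2R)$ and $R\ge gt$. Each basis vector is used on a subset of $Y$ of measure at most $\sigma(W)/2$. Therefore $\|f(\xi)-f(\zeta)\|_p\ge r/2$ on a set of pairs of measure at least $\frac3{16}\sigma(W)^2\ge\frac3{256}$.
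\end{proof}

\section{Proofs of Theorem~\ref{thm:sharp} and Theorem~\ref{thm:l1}}

We glue copies of one fixed space at $g$ different scales. The Poincar\'e inequalities of the copies multiply, while Proposition~\ref{prop:av} keeps the average distortion small.

\subsection{The building block}
Let $\Gamma=\F_2^m$. By Hoeffding's inequality, $6m$ random vectors have, with positive probability, the property that every nonzero linear functional equals $1$ on at least a quarter of them. After discarding zero vectors we obtain nonzero $s_1,\ldots,s_k\in\Gamma$, with $k\le6m$, that have this property. In particular they generate $\Gamma$. For every $y\in\Gamma$ and every $f:\Gamma\to\ell_p$,
\begin{equation}\label{eq:gadget}
\sum_{x\in\Gamma}\|f(x)-f(x+y)\|_p^p\le\frac4k\sum_{i=1}^k\sum_{x\in\Gamma}\|f(x)-f(x+s_i)\|_p^p.
\end{equation}
For $p=2$ this follows by expanding $f$ in characters. The case $p=1$ follows from the case $p=2$, since the square root of the $\ell_1$ metric is Hilbertian.

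Let $d_\Gamma$ be the word metric of $s_1,\ldots,s_k$, let $L$ be its diameter, and fix $\tau\in\Gamma$ with $d_\Gamma(0,\tau)=L$. Since $(k+1)^L\ge2^m$, we can fix $m=m(\e)$ so that
\begin{equation}\label{eq:L}
L\ge\max\{4^{2/\e},\ \log k\}.
\end{equation}

\subsection{The construction}
Fix $g\ge2$, put $t=L^g$, and fix an integer $R\ge gt$. Let $\mathcal T$ be the complete rooted $k$-ary tree with $g$ levels. Its leaves have height $0$ and its root has height $g-1$.

The group $GL_m(\F_2)$ is transitive on nonzero vectors. So we can choose automorphisms $(\phi_v)_{v\in\mathcal T}$ of $\Gamma$ such that $\phi_{v'}(\tau)=\phi_v(s_i)$ whenever $v'$ is the $i$th child of $v$. Define
$$
\tau_v\eqdef\phi_v(\tau),\qquad d_v(x,y)\eqdef L^{\mathrm{height}(v)}d_\Gamma(\phi_v^{-1}x,\phi_v^{-1}y).
$$
If $v'$ is a child of $v$, then
\begin{equation}\label{eq:agree}
\forall\,x\in\Gamma,\qquad d_v(x,x+\tau_{v'})=L^{\mathrm{height}(v)}=d_{v'}(x,x+\tau_{v'}).
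\end{equation}

Let $G_0$ be the graph with vertex set $\mathcal T$ in which each $v$ is joined to each of its children $v'$ by $|\Gamma|/2$ parallel edges, labeled by the cosets $\{x,x+\tau_{v'}\}$. For $x\in\Gamma$, the edges whose labels contain $x$ form a spanning tree $T_x$ of $G_0$. The degrees of $G_0$ are at most $\Delta=(k+1)|\Gamma|$, and $\log|G_0|\le g\log k\le R$. Let $G\to G_0$ be the covering of Lemma~\ref{lem:cover}. Define
$$
M\eqdef\{(x,T):\ x\in\Gamma,\ T\subseteq G\text{ is a lift of }T_x\}.
$$
By Lemma~\ref{lem:cover}(1), $n=|M|$ satisfies $\log n\asymp_\e R$.

For a vertex $b\in G$ that lies over $v\in\mathcal T$, call $M_b=\{(x,T)\in M:b\in T\}$ the \emph{block} of $b$. By the uniqueness of lifts, for each $x\in\Gamma$ this block has exactly one point with first coordinate $x$, which we denote by $[x,b]$. Give $M_b$ the metric $d_b([x,b],[y,b])=d_v(x,y)$. For fixed $v$, the blocks of the vertices over $v$ partition $M$. If $b$ and $b'$ are joined by an edge that lies over an edge labeled $\{x,x'\}$, then
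\begin{equation}\label{eq:shared}
[x,b]=[x,b']\qquad\text{and}\qquad[x',b]=[x',b'].
\end{equation}
By~\eqref{eq:agree}, the metrics $d_b$ and $d_{b'}$ agree on this pair of points.

Join any two distinct points of a block $M_b$ by an edge whose length is their $d_b$-distance. Let $\rho$ be the resulting shortest path distance, and equip $M$ with the metric $d=\min\{\rho,t\}$. Proposition~\ref{prop:av} applies with $T_{(x,T)}=T$, with $\beta(x,T)$ the vertex of $T$ over the root, and with $\ell=|\Gamma|$. It gives
\begin{equation}\label{eq:av M}
\Av_p(M)\lesssim_\e1+\frac{gt}{R^{1/p}}.
\end{equation}

\subsection{The lower bound on the distortion}

\begin{lemma}\label{lem:far}
If $b\in G$ lies over the root, then $d([x,b],[x+\tau_{\mathrm{root}},b])=t$ for every $x\in\Gamma$.
\end{lemma}

\begin{proof}
Denote the two points by $\xi$ and $\xi'$, so that $d_b(\xi,\xi')=t$. Suppose that they are joined by a path $\xi=\xi_0,\xi_1,\ldots,\xi_j=\xi'$ of length less than $t$. Then $j<t$. The trees of consecutive points meet, and each has diameter at most $2g$. So all of them lie in the ball $U=B(b,2gt)$ of $G$, which is a tree.

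We define $1$-Lipschitz functions $\psi_a:(M_a,d_a)\to\R$ for $a\in U$, moving outward from $b$. Put $\psi_b=d_b(\xi,\cdot)$. Suppose that $\psi_a$ is defined and $a'$ is a neighbor of $a$ that is farther from $b$. Let $\psi_{a'}$ agree with $\psi_a$ on the two points~\eqref{eq:shared} of the edge $aa'$, and extend it to a $1$-Lipschitz function on $M_{a'}$. This is possible because $d_a$ and $d_{a'}$ agree on these two points.

A point $\zeta=(y,T)$ is one of the two points~\eqref{eq:shared} of every edge of $T$. So, if $T\subseteq U$, then $\psi_a(\zeta)$ has the same value $\psi(\zeta)$ for all $a\in T$. The length of the $i$th edge of the path is thus at least $|\psi(\xi_i)-\psi(\xi_{i-1})|$. The total length is therefore at least $\psi(\xi')-\psi(\xi)=t$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $c_p(M)\ge t/4^g\ge t^{1-\e/2}$.
\end{lemma}

\begin{proof}
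Let $f:M\to\ell_p$ be noncontracting and $D$-Lipschitz. For $v\in\mathcal T$ and $y\in\Gamma$ put
$$
E_v(y)\eqdef\sum_{b\text{ over }v}\ \sum_{x\in\Gamma}\big\|f([x,b])-f([x+y,b])\big\|_p^p.
$$
Applying~\eqref{eq:gadget} in each block, after composing with $\phi_v$, gives
$$
E_v(\tau_v)\le\frac4k\sum_{i=1}^kE_v(\phi_v(s_i)).
$$
If $v'$ is the $i$th child of $v$, then $\phi_v(s_i)=\tau_{v'}$, and $E_v(\tau_{v'})=E_{v'}(\tau_{v'})$ by~\eqref{eq:shared}. If $v$ is a leaf, then $E_v(\phi_v(s_i))\le nD^p$. By induction on the height, $E_{\mathrm{root}}(\tau_{\mathrm{root}})\le4^gnD^p$. On the other hand, $E_{\mathrm{root}}(\tau_{\mathrm{root}})\ge nt^p$ by Lemma~\ref{lem:far}. So $D\ge t/4^g$. The second inequality follows from~\eqref{eq:L}.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:sharp} and Theorem~\ref{thm:l1}]
Given $\alpha\in[0,\frac12]$, choose
$$
R=\big\lceil(gt)^{1/(\alpha+1/2)}\big\rceil\ge gt.
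$$
By~\eqref{eq:av M}, $\Av_2(M)\lesssim_\e R^\alpha$. Since $g\le\log t$, Lemma~\ref{lem:lower} gives
$$
c_2(M)\gtrsim_\e(gt)^{1-\e}\gtrsim R^{\alpha+\frac12-\e}.
$$
As $\log n\asymp_\e R$ and $g$ is arbitrary, this proves Theorem~\ref{thm:sharp}. When $\alpha=\frac12$ we have $R=gt$. The same two estimates with $p=1$ then give $\Av_1(M)\lesssim_\e1$ and $c_1(M)\gtrsim_\e R^{1-\e}$, which proves Theorem~\ref{thm:l1}.
\end{proof}

\section*{Appendix: average distortion without Markov type}

Recall that $X$ has Markov type $p$ if there is $\Lambda<\infty$ such that
$$
\sum_{i,j}(A^t)_{ij}d_X(x_i,x_j)^p\le\Lambda^pt\sum_{i,j}a_{ij}d_X(x_i,x_j)^p
$$
for all $t\in\N$, all symmetric stochastic matrices $A=(a_{ij})$ and all points $x_i\in X$.

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
For an integer $t\ge4$, apply Lemma~\ref{lem:cover} with $R=t^2$ to the graph that has two vertices and three parallel edges. This yields a $3$-regular graph $G$. Let $M_t$ be its vertex set, with the metric $\min\{d_G,t\}$. Proposition~\ref{prop:av}, with $T_\xi=B(\xi,1)$, $\beta(\xi)=\xi$, $g=1$ and $\ell=4$, shows that $\Av_2(M_t)\lesssim1$.

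During its first $t$ steps, the simple random walk on $G$ stays in a ball that is a tree. So its expected distance from the starting point at time $t$ is at least $t/3$. Consequently the Markov type $p$ constant of $M_t$ is at least $t^{1-1/p}/3$.

Choose a base point in each $M_t$. Let $X$ consist of the sequences in $\prod_{t\ge4}M_t$ that differ from the base points in finitely many coordinates, with the $\ell_2$-sum of the metrics. Then $X$ contains each $M_t$ isometrically, so it has no Markov type $p>1$. Applying~\eqref{eq:av} to each marginal of a finitely supported measure on $X$, and taking the direct sum of the resulting maps, gives $\Av_2(X)\le\sup_t\Av_2(M_t)<\infty$.
\end{proof}

\end{document}
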